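# Homomorphisms to mapping class groups and the virtual first Betti number

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behrstock, Druţu and Sapir proved that a group with property (T) has only finitely many conjugacy classes of homomorphisms to each mapping class group. We determine exactly which finitely generated groups have this finiteness property: those in which no subgroup of finite index maps onto $\mathbb Z$. We also show that a finitely presented group with infinitely many conjugacy classes of non-elementary homomorphisms to a mapping class group is large.

## 1. Introduction

Let $S$ be a connected orientable surface of finite type, with boundary components treated as punctures. Its mapping class group $\mathrm{Mod}(S)$ may be taken with or without orientation-reversing classes.

### Previous results

Suppose that a finitely generated group $\Gamma$ has infinitely many conjugacy classes of homomorphisms to $\mathrm{Mod}(S)$. Behrstock, Druţu and Sapir proved that $\Gamma$ does not have property (T) [BDS, Corollary 6.3]. The strongest published conclusions I know of are in their addendum [BDS2], which uses work of Bestvina, Bromberg and Fujiwara:

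- a finite index subgroup of $\Gamma$ acts on an $\mathbb R$-tree without a global fixed point;
- if $\Gamma$ is finitely presented, a finite index subgroup splits as an amalgam or HNN extension.

The addendum records that Groves had announced the splitting theorem and stronger versions of it. I know of no published account of these. The usual route from finitely presented to finitely generated groups is equational noetherianity [GH]. Ohana [Oh] proved this property for a class of hierarchically hyperbolic groups that excludes mapping class groups. We do not use it.

### New results

**Theorem A.** *For every $S$ and every odd prime $p$ there is a normal subgroup $G$ of finite index in $\mathrm{Mod}(S)$ with the following property. If a finitely generated group $\Gamma$ has infinitely many conjugacy classes of homomorphisms to $\mathrm{Mod}(S)$, then for one of these homomorphisms $\varphi$, the group $\varphi^{-1}(G)$ maps onto $\mathbb Z$ or onto $\mathbb Z/p*\mathbb Z/p$.*

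*In particular, $\Gamma$ has a subgroup that maps onto $\mathbb Z$ and whose index is bounded in terms of $S$ alone.*

The last sentence follows because $\mathbb Z/3*\mathbb Z/3$ has a free subgroup of index 3. Theorem A implies all three conclusions above, and it gives the splitting without finite presentability. It also gives the optimal form of the finiteness theorem.

**Corollary B.** *For a finitely generated group $\Gamma$ the following are equivalent.*

1. *For every $S$, there are only finitely many conjugacy classes of homomorphisms $\Gamma\to\mathrm{Mod}(S)$.*
2. *Every finite index subgroup of $\Gamma$ has finite abelianization.*

Condition (2) is strictly weaker than the earlier hypotheses, even for finitely presented groups. For example, it holds for $\mathrm{SL}_2(\mathbb Z[1/2])$, which splits.

The introduction of [BDS] asks whether, given $S$, there is a surface $S'$ with infinitely many conjugacy classes of homomorphisms $\mathrm{Mod}(S)\to\mathrm{Mod}(S')$. By Corollary B, this is equivalent to Ivanov's question [Iv2] of whether $\mathrm{Mod}(S)$ virtually maps onto $\mathbb Z$.

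A homomorphism to $\mathrm{Mod}(S)$ is *non-elementary* if its image contains two independent pseudo-Anosov elements. A group is *large* if a finite index subgroup maps onto a non-abelian free group.

**Theorem C.** *A finitely presented group with infinitely many conjugacy classes of non-elementary homomorphisms to $\mathrm{Mod}(S)$ is large.*

I do not know whether Theorem C holds for all finitely generated groups.

### Method

As in [BDS2], we pass to a Bestvina–Paulin limit action on an $\mathbb R$-tree. The new ingredient is the pro-$p$ topology. We show that arc stabilizers are controlled by subgroups that are closed in this topology (Section 4). We then show that such an action is detected by first homology (Section 5).

The model is Lubotzky's argument [Lu] that a splitting over a separable subgroup gives virtually free quotients. Working with finite $p$-groups bounds the index, and this bound is what removes finite presentability.

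## 2. Tools

Fix an odd prime $p$ and a non-principal ultrafilter $\omega$ on $\mathbb N$. The expressions "almost surely" (a.s.), $o(\cdot)$ and $O(\cdot)$ refer to $\omega$. Until Section 6, assume that $S$ has genus $g$ and $m$ punctures with $3g-3+m\ge2$.

A *curve* is an isotopy class of essential non-peripheral simple closed curves. A *domain* is an isotopy class of connected essential subsurfaces other than pairs of pants. Annuli and $S$ itself are domains. The curve graphs $\mathcal C(Y)$ of domains are uniformly hyperbolic [MM1, MM2].

### 2.1. The subgroup $G$

Let $\mathrm{Mod}(S)[p]$ be the group of orientation-preserving classes that act trivially on $H_1(S;\mathbb F_p)$.

**(G1)** [Pa] The group $\mathrm{Mod}(S)[p]$ is residually a finite $p$-group.

**(G2)** [Iv1, Chapters 1 and 3] It is torsion-free. Each of its elements fixes all its periodic curves, and preserves each complementary component of any multicurve that it fixes.

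**(G3)** [BBF1, §5] The domains can be coloured with finitely many colours so that, for distinct domains of the same colour, the boundary of each cuts the other. The colouring can be chosen so that a finite index subgroup of $\mathrm{Mod}(S)$ preserves every colour.

Fix a normal subgroup $G$ of finite index in $\mathrm{Mod}(S)$ that lies in $\mathrm{Mod}(S)[p]$ and preserves every colour. Give $G$ its pro-$p$ topology, which is Hausdorff by (G1). For a non-empty set $\Lambda$ of curves, let $\mathrm{Fix}(\Lambda)$ be the subgroup of $G$ fixing every curve in $\Lambda$.

**Lemma 2.1.** *The subgroups $\mathrm{Fix}(\Lambda)$ are closed. They are root-closed: if $g\in G$ and $g^k\in\mathrm{Fix}(\Lambda)$ for some $k\ge1$, then $g\in\mathrm{Fix}(\Lambda)$. Strict chains of such subgroups have bounded length. If $\Lambda$ fills $S$, then $\mathrm{Fix}(\Lambda)=1$.*

*Proof.* The stabilizer of a curve is the centralizer of any non-trivial power of its Dehn twist that lies in $G$. Centralizers in Hausdorff groups are closed. Root-closedness follows from (G2).

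If $g\in\mathrm{Fix}(\Lambda)$, a power of $g$ is the identity on the possibly disconnected subsurface filled by $\Lambda$. By (G2), $g$ fixes every curve isotopic into that subsurface, and $g=1$ if the subsurface is $S$. So $\mathrm{Fix}(\Lambda)$ depends only on the filled subsurface.

In a strictly decreasing chain of groups $\mathrm{Fix}(\Lambda_i)$, we may replace $\Lambda_i$ by $\Lambda_1\cup\dots\cup\Lambda_i$. The filled subsurfaces then increase strictly, and such chains have bounded length. ∎

### 2.2. Hyperbolic spaces

We use the construction of [BBF1], as refined in [BBFS, Theorems 4.1 and 6.3]. The form below is stated in [BBF2, §2.3].

Fix a colour and consider only domains of that colour. There are a constant $\theta>0$ and $G$-equivariant projections $\pi_Y(Z)\subset\mathcal C(Y)$, defined for $Y\ne Z$. They have diameter at most $\theta$ and are uniformly close to the usual subsurface projections.

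For a point $x\in\mathcal C(Z)$, put $\pi_Z(x)=\{x\}$, and put $\pi_Y(x)=\pi_Y(Z)$ for $Y\ne Z$. Write $d_Y(a,b)=\operatorname{diam}(\pi_Y(a)\cup\pi_Y(b))$. The projections satisfy
$$d_Y(a,Z)>\theta\quad\Longrightarrow\quad \pi_Z(a)=\pi_Z(Y).\tag{S}$$
Here $Y\neq Z$, and $a$ is a third domain or a point. The case of a point follows from that of a domain: for $a\in\mathcal C(Y)$ the conclusion is a definition, and for $a\in\mathcal C(Z)$ the hypothesis fails.

Put $L=4\theta$ and
$$D(x,y)=\{Y: d_Y(x,y)\ge L\},\qquad \sigma(x,y)=\sum_{Y\in D(x,y)}d_Y(x,y).$$
Adding edges to the disjoint union of the $\mathcal C(Y)$ gives a hyperbolic geodesic space $X$ with an isometric $G$-action. For some $\kappa\geq1$ and all points $x,y$ of the curve graphs,
$$\kappa^{-1}\sigma(x,y)\le d_X(x,y)\le\kappa\,\sigma(x,y)+\kappa.\tag{D}$$

We also use the following results.

**(G4)** [BBF1, §5] The orbit map from $G$ to the product of the spaces $X$, one for each colour, is a quasi-isometric embedding. This follows from (D) and the distance formula of [MM2].

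**(G5)** [Bo1] For non-annular $Y$, the image of the stabilizer of $Y$ in $\mathrm{Isom}\,\mathcal C(Y)$ acts acylindrically. That is, for each $R$ there are $R'$ and $N$ such that at most $N$ elements move each of two given points at distance $\ge R'$ by at most $R$. The constants can be taken independent of $Y$. In complexity one this is the familiar statement for the Farey graph.

**(G6)** [BDS, Theorem 6.2 and its proof] Let $\Gamma$ be finitely generated and let $\varphi_n:\Gamma\to\mathrm{Mod}(S)$ be pairwise non-conjugate. After conjugating the $\varphi_n$, there are $\lambda_n\to\infty$ such that the function $\gamma\mapsto\lim_\omega|\varphi_n(\gamma)|/\lambda_n$ is finite and unbounded. Here $|\cdot|$ is word length.

This says that the Bestvina–Paulin action on the asymptotic cone has unbounded orbits. It also follows from the median structure of the cone [BDS] and the associated CAT(0) metric [Bo2].

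**(G7)** [Ma] There is a constant $w$ such that, if a finite subset of $G$ generates a group that is not virtually abelian, then two words of length at most $w$ in that subset generate a free group of rank two.

### 2.3. Trees

Arcs are non-degenerate, and their stabilizers are pointwise stabilizers. Two arcs *overlap* if their intersection is an arc.

An action of $H$ on a non-degenerate $\mathbb R$-tree $W$ is *indecomposable* if, for any arcs $I,J\subset W$, the arc $I$ is covered by translates $h_1J,\dots,h_rJ$ in which consecutive translates overlap. Such an action is minimal and has no global fixed point [Gu, Lemma 1.19].

**(T1)** *Let a finitely presented group $\Gamma$ act on an $\mathbb R$-tree $T$ without a global fixed point. Then one of the following holds.*

- *(a) $\Gamma$ acts on a simplicial metric tree $T'$, without inversions and with finite quotient, and there is an equivariant map $f:T'\to T$ that is isometric on each edge.*
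- *(b) $\Gamma$ is the fundamental group of a finite graph of groups in which some vertex group $H$ acts indecomposably on a subtree $W\subset T$, and each edge group incident to $H$ fixes a point of $W$.*

Indeed, there is a morphism to $T$ from a geometric $\Gamma$-tree [LP]. That tree is a finite graph of actions whose non-degenerate vertex trees are indecomposable or are arcs without interior branch points [Gu, Proposition 1.25]. If only arcs occur, subdividing gives (a). Otherwise (b) holds, since morphisms preserve indecomposability [Gu, Lemma 1.19].

**(T2)** [Gu, Theorem 5.1 and Lemma 1.18] *Let $H$ be finitely generated relative to subgroups $P_1,\dots,P_k$. Suppose $H$ acts indecomposably on $W$, with trivial arc stabilizers and with each $P_i$ fixing a point. Then one of the following holds:*

- *$W$ is a line;*
- *$H$ splits non-trivially over the trivial group, relative to the $P_i$;*
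- *$H$ is the fundamental group of a compact 2-orbifold and $W$ is dual to an arational measured foliation. In this case point stabilizers are finite or peripheral.*

Finally, let a finitely generated group $\Gamma$ be the fundamental group of a finite graph of groups. Each vertex group is finitely generated relative to its incident edge groups [Gu, §1.4]. A one-edge splitting of a vertex group relative to its incident edge groups *extends* to a one-edge splitting of $\Gamma$ with the same edge group: refine the graph of groups, then collapse the old edges.

## 3. Order and standard paths

The facts in this section are essentially in [BBF1, BBFS]. We derive them from (S) and (D). All domains have one fixed colour.

For distinct $Y,Z\in D(x,y)$, write $Y<Z$ if $\pi_Y(Z)=\pi_Y(y)$ and $\pi_Z(Y)=\pi_Z(x)$.

**Lemma 3.1.** *This is a total order on $D(x,y)$. If $Y<Z$, then the elements strictly between $Y$ and $Z$ are exactly the domains $U\ne Y,Z$ with $d_U(Y,Z)\ge L$.*

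*Proof.* One of $d_Y(x,Z)$ and $d_Y(y,Z)$ exceeds $\theta$. In the first case (S) gives $\pi_Z(Y)=\pi_Z(x)$. Then $d_Z(y,Y)>\theta$, so $\pi_Y(Z)=\pi_Y(y)$ and $Y<Z$. In the second case $Z<Y$, by symmetry. The two relations cannot both hold, since $\operatorname{diam}\pi_Y(Z)\le\theta$.

If $Y<U<Z$, then $d_U(Y,Z)=d_U(x,y)\ge L$. Hence $\pi_Y(Z)=\pi_Y(U)=\pi_Y(y)$, so $d_Y(x,Z)>\theta$ and $Y<Z$.

Conversely, suppose $Y<Z$ and $d_U(Y,Z)\ge L$. Then $\pi_Y(U)=\pi_Y(Z)=\pi_Y(y)$. So $d_Y(x,U)>\theta$ and $\pi_U(x)=\pi_U(Y)$. Symmetrically, $\pi_Z(U)=\pi_Z(x)$ and $\pi_U(y)=\pi_U(Z)$. Thus $U\in D(x,y)$ and $Y<U<Z$. ∎

Write $D(x,y)=\{Y_1<\dots<Y_k\}$ and choose $a_i\in\pi_{Y_i}(x)$ and $b_i\in\pi_{Y_i}(y)$. The *standard path* visits $x,a_1,b_1,\dots,a_k,b_k,y$ in order. It follows a geodesic of $\mathcal C(Y_i)$ from $a_i$ to $b_i$, and geodesics of $X$ elsewhere.

By Lemma 3.1, $D(b_i,a_{i+1})$ is empty. The set $D(x,a_1)$ is also empty: for a member $U$, two applications of (S) would give $\pi_{Y_1}(U)=\pi_{Y_1}(x)$ and $\pi_U(y)=\pi_U(Y_1)$, so that $U<Y_1$. Likewise $D(b_k,y)$ is empty. So the connecting geodesics have length at most $\kappa$.

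For $q\in[a_i,b_i]$ and $q'\in[a_j,b_j]$, it follows that the subpath between them has length at most
$$(1+\kappa/L)\,\sigma(q,q')+2L+\kappa.$$
By (D), standard paths are therefore uniform quasi-geodesics.

## 4. Arc stabilizers in the limit tree

Fix a colour with its space $X$, a base point $x_0\in X$, and numbers $\lambda_n\to\infty$. The ultralimit
$$T=\lim\nolimits_\omega(X,d_X/\lambda_n,x_0)$$
is an $\mathbb R$-tree. Let $G^\omega$ be the ultrapower of $G$. The subgroup
$$\mathcal G=\{(g_n)\in G^\omega: d_X(x_0,g_nx_0)=O(\lambda_n)\}$$
acts on $T$. Write $\mathcal G_J$ for the stabilizer of an arc $J$.

Call a subgroup of $G^\omega$ *closed* if it is an ultraproduct $\prod_\omega K_n$ of closed subgroups of $G$. Call it a *fixator* if it has the form $\prod_\omega\mathrm{Fix}(\Lambda_n)$. By Lemma 2.1, fixators are closed and root-closed, and strict chains of fixators have bounded length. Finite intersections of fixators are fixators. By the bound on chains, so are arbitrary intersections.

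Let $\tau$ be stable translation length on $X$, without rescaling. Call $h=(h_n)$ *$X$-loxodromic* if $\lim_\omega\tau(h_n)>0$. Such an element may still fix points of $T$.

Suppose $K=\prod_\omega K_n$ fixes a point $\lim_\omega z_n$ of $T$. Then $K_n$ a.s. has bounded orbits, since otherwise we could choose $k_n\in K_n$ moving $z_n$ by more than $\lambda_n$. In particular, $K$ contains no $X$-loxodromic element.

**Proposition 4.1.** *Every arc of $T$ contains an arc $J$ with the following properties.*

1. *$J$ is stable: $\mathcal G_{J'}=\mathcal G_J$ for every arc $J'\subset J$.*
2. *$[\mathcal G_J,\mathcal G_J]$ is contained in a fixator.*
3. *One of the following holds:*
   - *(a) $\mathcal G_J$ is a fixator;*
   - *(b) the fixed set of $\mathcal G_J$ is a line $\ell$, and $\mathcal G_J$ lies in a closed subgroup $E$ such that $E\cap\mathcal G$ acts on $\ell$ by translations.*

We call such an arc *good*, of type (a) or (b). The proof needs three lemmas.

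**Lemma 4.2.** *Let $h\in\mathcal G$ be $X$-loxodromic and fix a point of $T$. Then its fixed set is a line $\ell$. Let $K$ be a closed subgroup that fixes a point of $T$ and is normalized by $h$. Then*
$$E(h,K)=\{g\in G^\omega: gKg^{-1}=K,\ [g,h]\in K\}$$
*is a closed subgroup, and $E(h,K)\cap\mathcal G$ acts on $\ell$ by translations.*

*Proof.* Let $A_n$ be a uniform quasi-geodesic joining the two fixed points of $h_n$ at infinity. Then $h_n$ moves the points of $A_n$ by $\tau(h_n)+O(1)$. Fix $k$ so that $k\tau(h_n)$ is a.s. large compared with the hyperbolicity constant. For all $z\in X$,
$$d_X(z,h_n^kz)\ge 2d_X(z,A_n)+k\tau(h_n)-O(1).$$
Since $h$ has a fixed point, $\tau(h_n)=o(\lambda_n)$ and the fixed set of $h$ is the line $\ell=\lim_\omega A_n$.

The normalizer of $K_n$ is closed, and so is the condition $[g,h_n]\in K_n$. Thus $E(h,K)$ is closed. For $g\in E(h,K)$, a.s. we have $g_nh_n^jg_n^{-1}\in h_n^jK_n$ for all $j\in\mathbb Z$. As $K_n$ has bounded orbits, $g_n$ fixes both endpoints of $A_n$. This proves the last assertion. ∎

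For a sequence of domains $Y=(Y_n)$, call the subtree $T_Y=\lim_\omega\mathcal C(Y_n)$ a *piece*. It is *annular* if $Y_n$ is a.s. an annulus.

**Lemma 4.3.** *If $g\in\mathcal G$ fixes an arc of $T_Y$, then $g_nY_n=Y_n$ a.s.*

*Proof.* Represent the endpoints by $a_n,b_n\in\mathcal C(Y_n)$. By (D), both $d_{Y_n}(a_n,g_na_n)$ and $d_{Y_n}(b_n,g_nb_n)$ are $o(\lambda_n)$, while $d_{Y_n}(a_n,b_n)$ is not. So $d_{Y_n}(g_na_n,g_nb_n)>\theta$ a.s. This is impossible if $g_nY_n\ne Y_n$. ∎

**Lemma 4.4.** *Let $J$ be an arc containing no arc of an annular piece. There is a fixator $F$ such that $F$ fixes a point of $J$, $[\mathcal G_J,\mathcal G_J]\subset F$, and every element of $\mathcal G_J\setminus F$ is $X$-loxodromic.*

*Proof.* **Case 1: $J$ contains an arc of a non-annular piece $T_Y$.** This is the usual acylindricity argument, as in [BDS, §5]. Shrinking $J$ only enlarges $\mathcal G_J$, so we may assume $J\subset T_Y$.

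Let $F_n\le G$ be the group fixing all vertices of $\mathcal C(Y_n)$. The fixator $F=\prod_\omega F_n$ fixes $J$. By Lemma 4.3, $\mathcal G_J$ maps with kernel $F$ to
$$Q=\prod\nolimits_\omega \mathrm{Stab}_G(Y_n)/F_n.$$
The group $Q$ is torsion-free, by Lemma 2.1.

Let $c_n$ be geodesics of $\mathcal C(Y_n)$ with limit $J$. An element $g\in\mathcal G_J$ moves their endpoints by $o(\lambda_n)$. By hyperbolicity, away from an $o(\lambda_n)$-neighbourhood of the endpoints, $g_n$ acts on $c_n$ as a translation up to a uniformly bounded error. If $g$ is a commutator in $\mathcal G_J$, the amount of translation is uniformly bounded. The same holds if $g$ is not $X$-loxodromic, because by (D) the translation length of $g_n$ on $\mathcal C(Y_n)$ then tends to zero.

So there is a constant $R$ such that each element of either kind a.s. moves the middle third of $c_n$ by at most $R$. By (G5), these elements have only finitely many images in $Q$.

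Powers of an element that is not $X$-loxodromic are again not $X$-loxodromic. Such an element therefore has finite order in $Q$, so it lies in $F$. A group with finitely many commutators has finite derived subgroup. Hence the image of $\mathcal G_J$ in $Q$ is abelian.

**Case 2: $J$ contains no arc of any piece.** Represent the endpoints of $J$ by points $x_n,y_n$ of curve graphs. The standard paths from $x_n$ to $y_n$ have limit $J$. So the assumption of this case gives
$$\max_{U\in D(x_n,y_n)}d_U(x_n,y_n)=o(\lambda_n).$$
Every point of $J$ is therefore of the form $z(Y)=\lim_\omega\pi_{Y_n}(x_n)$ with $Y_n\in D(x_n,y_n)$. Call $Y=(Y_n)$ *inner* if $z(Y)$ is in the interior of $J$. We now omit the index $n$, and statements hold almost surely.

*Claim: if $Y$ is inner and $g\in\mathcal G_J$, then $\pi_Y(gx)=\pi_Y(x)$ and $\pi_Y(gy)=\pi_Y(y)$.*

Let $V$ be the predecessor of $Y$ in $D(x,y)$. Since $Y$ is inner, $V$ exists and $\sum_{U<V}d_U(x,y)$ is not $o(\lambda_n)$.

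Suppose $d_V(x,gx)>\theta$. For every $U<V$ we have $\pi_V(U)=\pi_V(x)$, so (S) gives $\pi_U(gx)=\pi_U(V)=\pi_U(y)$. Then
$$\sigma(x,gx)\ge\sum_{U<V}d_U(x,y),$$
which contradicts $d_X(x,gx)=o(\lambda_n)$.

Hence $d_V(x,gx)\le\theta$, and so $d_V(gx,Y)=d_V(gx,y)\ge L-\theta>\theta$. Now (S) gives $\pi_Y(gx)=\pi_Y(V)=\pi_Y(x)$. The statement for $y$ is symmetric, and the claim is proved.

Apply the claim to $g^{-1}$ and translate by $g$. This gives
$$\pi_{gY}(x)=g\pi_Y(x),\qquad \pi_{gY}(y)=g\pi_Y(y).$$
Thus $gY\in D(x,y)$ and $z(gY)=gz(Y)=z(Y)$. So $g$ permutes the inner domains, and the same formulas show that it preserves their order. By Lemma 3.1, it also preserves the number of domains between two of them.

Let $i(Y)\in\mathbb Z^\omega$ denote the position of $Y$ in $D(x,y)$. It follows that
$$s(g)=i(gY)-i(Y)$$
is independent of the inner domain $Y$. Hence $s:\mathcal G_J\to\mathbb Z^\omega$ is a homomorphism.

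Choose inner domains $Y<Z$ and let $F=\prod_\omega\mathrm{Fix}(\partial Y_n\cup\partial Z_n)$. By (G2), $F$ is the common stabilizer of $Y$ and $Z$. It preserves $\pi_Z(Y)=\pi_Z(x)$, so it fixes $z(Z)$. It contains $\ker s$, and hence contains $[\mathcal G_J,\mathcal G_J]$.

Finally, let $g\in\mathcal G_J\setminus F$. Then $s(g)\ne0$, so $gY$ lies strictly between $Y$ and $g^2Y$. By Lemma 3.1 and equivariance,
$$d_{g^jY}(g^{j-1}Y,g^{j+1}Y)\ge L\qquad\text{for all }j\in\mathbb Z.$$
Take $u\in\mathcal C(Y)$ and $k\geq 2$. For $0<j<k$, induction using (S) gives
$$\pi_{g^jY}(u)=\pi_{g^jY}(g^{j-1}Y),\qquad \pi_{g^jY}(g^ku)=\pi_{g^jY}(g^{j+1}Y).$$
So $gY<\dots<g^{k-1}Y$ in $D(u,g^ku)$. By (D), $d_X(u,g^ku)\ge(k-1)L/\kappa$. Thus $\tau(g_n)\ge L/\kappa$ a.s. ∎

*Proof of Proposition 4.1.* Let $I$ be the given arc.

Suppose first that $I$ contains an arc $J$ of an annular piece $T_Y$. Let $h_n$ be the $k$-th power of the Dehn twist about $Y_n$, where $k=[\mathrm{Mod}(S):G]$. It moves all points of $\mathcal C(Y_n)$ a bounded distance, and its translation length is bounded below. So $h\in\mathcal G_J$ is $X$-loxodromic.

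The centralizer $E=E(h,1)$ is the stabilizer of $Y$, which is a fixator. By Lemma 4.3, it contains $\mathcal G_{J'}$ for every arc $J'\subset J$. By Lemma 4.2, each $\mathcal G_{J'}$ is then the pointwise stabilizer of the fixed line of $h$. So $J$ is good of type (b).

Now suppose that $I$ contains no such arc. For an arc $J\subset I$, let $K_J$ be the intersection of the fixators given by Lemma 4.4 for all subarcs of $J$. It is a fixator. It fixes a dense subset of $J$, so it lies in $\mathcal G_J$. It contains $[\mathcal G_J,\mathcal G_J]$, and it consists exactly of the elements of $\mathcal G_J$ that are not $X$-loxodromic. In particular, $K_J\subset K_{J'}$ whenever $J'\subset J$.

Choose $J$ so that $K=K_J$ is maximal. Then $K_{J'}=K$ for every $J'\subset J$. If $\mathcal G_{J'}=K$ for all such $J'$, then $J$ is good of type (a).

Otherwise, after shrinking $J$, there is an $X$-loxodromic $h\in\mathcal G_J$. For each $J'\subset J$, the group $\mathcal G_{J'}$ normalizes $K$ and is abelian modulo $K$, so it lies in $E(h,K)$. By Lemma 4.2, it is the pointwise stabilizer of the fixed line of $h$. So $J$ is good of type (b). ∎

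## 5. From the limit tree to quotients

In this section $\Gamma$ is finitely presented, and $\varphi_n:\Gamma\to G$ are homomorphisms such that $\varphi=(\varphi_n)$ takes values in $\mathcal G$. Thus $\Gamma$ acts on $T$.

For $C\le\Gamma$, let $\mathrm{cl}(C)$ be the union of the closures of the finitely generated subgroups of $C$, taken in the pro-$p$ topology of $\Gamma$. It is a subgroup.

**Lemma 5.1.** *Let $K\le G^\omega$ be closed.*

1. *If $\varphi(C)\subset K$, then $\varphi(\mathrm{cl}(C))\subset K$.*
2. *If $\varphi(C)$ normalizes $K$ and $\varphi([C,C])\subset K$, then the same is true of $\mathrm{cl}(C)$.*

*Proof.* We may assume that $C$ is finitely generated. Each hypothesis is then a finite set of conditions on generators, so it holds a.s. for $\varphi_n$ and $K_n$. Homomorphisms are continuous for pro-$p$ topologies. The conclusions follow because $K_n$, its normalizer, and the set of pairs with commutator in $K_n$ are all closed. ∎

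Say that $C$ is *$p$-dense* in a larger group $B$ if $B$ is finitely generated relative to $C$ and the map $H_1(C;\mathbb F_p)\to H_1(B;\mathbb F_p)$ is onto.

**Lemma 5.2.** *Let $C$ be $p$-dense in $B\le\Gamma$. Then $B\subset\mathrm{cl}(C)$, and $B$ fixes every arc of $T$ that $C$ fixes.*

*Proof.* Given $b\in B$, write $B=\langle C,b_1,\dots,b_r\rangle$ with $b_1=b$. Express each $b_j$ as an element of $C$ times a product of commutators and $p$-th powers of words in these generators. Let $C_0$ be generated by the finitely many elements of $C$ that occur, and put $B_0=\langle C_0,b_1,\dots,b_r\rangle$. Then
$$B_0=C_0\,[B_0,B_0]\,B_0^p.$$
By the Burnside basis theorem, $C_0$ maps onto every finite $p$-group quotient of $B_0$. So $B_0$ lies in the closure of $C_0$, and $b\in\mathrm{cl}(C)$.

Suppose $C$ fixes an arc $I$, and let $J\subset I$ be good. In type (a), $b$ fixes $J$ by Lemma 5.1(1).

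In type (b), the same lemma gives $\varphi(B_0)\subset E$. So $B_0$ translates along $\ell$, and $C_0$ acts trivially on $\ell$. The group $M\le\mathbb R$ of these translations is finitely generated and satisfies $M=pM$. Hence $M=0$, and again $b$ fixes $J$.

Good arcs have dense union in $I$, so $b$ fixes $I$. ∎

**Lemma 5.3.** *If $\Gamma=A*_CB$ does not map onto $\mathbb Z/p*\mathbb Z/p$, then $C$ is $p$-dense in $A$ or in $B$.*

*Proof.* Both factors are finitely generated relative to $C$. If $C$ is $p$-dense in neither, then each factor has a surjection to $\mathbb Z/p$ that kills $C$. These combine to a surjection onto the free product. ∎

**Proposition 5.4.** *Suppose that $\Gamma$ fixes no point of $T$ and does not map onto $\mathbb Z/p*\mathbb Z/p$. Then one of the following holds:*

- *(i) $\Gamma$ acts by translations on an invariant line in $T$;*
- *(ii) $\Gamma$ is an HNN extension $A*_C$ in which $C$ fixes an arc of $T$;*
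- *(iii) $\Gamma$ is an HNN extension $A*_C$ with $A\not\subset\mathrm{cl}(C)$.*

*In each case $\Gamma$ maps onto $\mathbb Z$.*

*Proof.* Apply (T1).

**Step 1: the simplicial case.** Suppose (T1)(a) holds. The stabilizer of an edge $e$ of $T'$ fixes the arc $f(e)$. If the quotient graph is not a tree, we get (ii).

Otherwise, lift the quotient to a finite subtree of $T'$. Each edge $e$ of this subtree expresses $\Gamma$ as an amalgam. By Lemmas 5.3 and 5.2, one of its two factors fixes $f(e)$. Orient $e$ away from the side of such a factor.

A finite oriented tree has a vertex $v$ toward which all incident edges point. The group $\Gamma$ is generated by the stabilizer of $v$ and the factors on the far sides of these edges. All of these groups fix $f(v)$, which is a contradiction.

**Step 2: stabilizers in the indecomposable case.** From now on let $H$ and $W$ be as in (T1)(b). Choose a good arc $J\subset W$ and put $K=\mathcal G_J$. We show that $\varphi(H)$ normalizes $K$, and that $\mathcal G_I=K$ for every arc $I\subset W$.

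Given $I$, choose an arc of $W$ overlapping both $I$ and $J$. Cover it by translates $h_1J,\dots,h_rJ$ with consecutive translates overlapping. Overlapping stable arcs have equal stabilizers, and one of the translates overlaps $J$. So all of them have stabilizer $K$. One of them overlaps $I$. Hence $\mathcal G_I\subset K$, with equality if $I$ is stable.

Taking $I=hJ$ for $h\in H$ shows that $\varphi(H)$ normalizes $K$. These translates cover $W$, so $K$ fixes $W$. This proves the assertion.

Put $N=H\cap\varphi^{-1}(K)$. Then $N$ is the kernel of the action of $H$ on $W$, and $H/N$ acts with trivial arc stabilizers.

**Step 3: $W$ is a line.** Since $p$ is odd, $\langle h^2\rangle$ is $p$-dense in $\langle h\rangle$ for every $h$. By Lemma 5.2, no element of $H$ acts on $W$ as a reflection. So $H$ acts by translations, and its incident edge groups lie in $N$.

It follows that $H/N$ is a non-trivial finitely generated subgroup of $\mathbb R$. In particular, $N$ is not $p$-dense in $H$.

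It also follows that $\Gamma=H*_NB$, where $B$ is the fundamental group of the graph of groups obtained by replacing $H$ with $N$. By Lemma 5.3, $N$ is $p$-dense in $B$. By Lemma 5.2, $B$ fixes $W$ pointwise. This gives (i).

**Step 4: $W$ is not a line.** The minimal tree $W$ is then not contained in a line, so $J$ has type (a). Thus $K$ is a fixator. It is root-closed, so $H/N$ is torsion-free. Apply (T2) to $H/N$, relative to the images of the incident edge groups.

Suppose first that $H/N$ splits over the trivial group. Pull back a non-trivial one-edge splitting to $H$, and extend it to a splitting of $\Gamma$ over $N$. If the result were an amalgam, each factor would contain an element of $H\setminus N$. But by Lemmas 5.3 and 5.2, one factor would fix $J$. So the result is an HNN extension, and (ii) holds.

In the remaining case $H/N=\pi_1(\Sigma)$, where $\Sigma$ is a compact surface because $H/N$ is torsion-free. Since $W$ is not a line, $\chi(\Sigma)<0$. Moreover, $\Sigma$ is neither a pair of pants nor a twice-holed projective plane, because all measured foliations on those surfaces have simplicial dual trees.

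Consequently $\Sigma$ contains a two-sided simple closed curve $c$ whose complementary components all have negative Euler characteristic. Indeed, take a two-sided non-separating curve if there is one. If there is none, $\Sigma$ is a sphere with at least four holes or a projective plane with at least three, and we take a curve enclosing two holes.

Cutting along $c$ splits $H$, relative to its incident edge groups, over the preimage $C$ of $\langle c\rangle$. The vertex groups of this splitting are non-abelian modulo $N$. On the other hand, $\varphi(C)$ normalizes $K$ and $[C,C]\subset N$. By Lemma 5.1(2), none of these vertex groups lies in $\mathrm{cl}(C)$.

Extend the splitting to $\Gamma$. By Lemmas 5.3 and 5.2, the result cannot be an amalgam. So it is an HNN extension, and (iii) holds. ∎

The next lemma is needed only for Theorem C.

**Lemma 5.5.** *Suppose that $\Gamma=A*_C$ is an HNN extension and is not large. Then $\mathrm{cl}(C)$ contains the kernel of the associated map $\Gamma\to\mathbb Z$. In particular, it contains $A$ and $[\Gamma,\Gamma]$.*

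*Proof.* Let $t$ be the stable letter, with $tCt^{-1}\subset A$. Choose a finite presentation of $\Gamma$ on generators $t,a_1,\dots,a_r$ with $a_i\in A$. For $C_0\le C$, put
$$\Gamma(C_0)=\langle\Gamma,s\mid scs^{-1}=tct^{-1}\ (c\in C_0)\rangle.$$
The assignment $a_i\mapsto a_i$, $t\mapsto s$ defines a homomorphism $\Gamma\to\Gamma(C)$. As there are only finitely many relators, it also defines a homomorphism $\Gamma\to\Gamma(C_0)$ for some finitely generated $C_0$.

Let $q:\Gamma\to Q$ be any finite quotient. Composition gives a homomorphism to a virtually free group,
$$\rho:\Gamma\to V=\langle Q,s\mid s\,q(c)\,s^{-1}=q(tct^{-1})\ (c\in C_0)\rangle.$$
Since $\Gamma$ is not large, $\rho(\Gamma)$ is virtually cyclic. It contains $s$, so it preserves the axis of $s$ in the Bass–Serre tree of $V$. It acts on this axis by translations, because $V$ preserves the orientation of edges.

One edge of the axis has stabilizer $q(C_0)$. So $\rho(\Gamma)\subset q(C_0)\langle s\rangle$, and $\rho$ sends each element of $t$-exponent zero into $q(C_0)$. The retraction $V\to Q$ given by $s\mapsto q(t)$ takes $\rho$ to $q$. Hence $q$ also sends each such element into $q(C_0)$. As $q$ was arbitrary, these elements lie in the closure of $C_0$. ∎

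## 6. Proofs of the main results

If $3g-3+m\le1$, then $\mathrm{Mod}(S)$ is virtually free, possibly finite. Take $G$ to be a free normal subgroup of finite index. Only finitely many conjugacy classes of homomorphisms from $\Gamma$ have finite image. For any other $\varphi$, the group $\varphi^{-1}(G)$ maps onto a non-trivial free group, which is non-abelian if $\varphi$ is non-elementary. This proves Theorems A and C for these surfaces.

For the remaining surfaces, let $G$ be as in Section 2.1. Let $\Gamma$ be finitely generated, and let $\varphi_n:\Gamma\to\mathrm{Mod}(S)$ be pairwise non-conjugate. Conjugate them and choose $\lambda_n$ as in (G6).

The group $\Gamma$ has finitely many subgroups of each index. So $\varphi_n^{-1}(G)$ is a.s. one subgroup $\Gamma_0$, and we discard the other values of $n$. The function in (G6) is subadditive, so it is still unbounded on $\Gamma_0$. By (G4), for some colour $\varphi=(\varphi_n)$ maps $\Gamma_0$ into $\mathcal G$, and $\Gamma_0$ has unbounded orbits in $T$.

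**Proof of Theorem A.** Write $\Gamma_0=\mathbb F/R$ with $\mathbb F$ free of finite rank. Both $\mathbb Z$ and $\mathbb Z/p*\mathbb Z/p$ embed in some $\mathrm{GL}_d(\mathbb C)$. By the Hilbert basis theorem, there is a finite set $R_0\subset R$ such that every homomorphism $\mathbb F\to\mathrm{GL}_d(\mathbb C)$ that kills $R_0$ also kills $R$.

The finitely presented group $\widetilde\Gamma=\mathbb F/\langle\!\langle R_0\rangle\!\rangle$ maps onto $\Gamma_0$. Composing with the $\varphi_n$ puts it in the setting of Section 5, with no fixed point in $T$. By Proposition 5.4, it maps onto $\mathbb Z$ or onto $\mathbb Z/p*\mathbb Z/p$. By the choice of $R_0$, this surjection factors through $\Gamma_0$. ∎

**Proof of Corollary B.** Theorem A shows that (2) implies (1). For the converse we use the standard realization of wreath products in mapping class groups (compare [Br]).

If (2) fails, some normal subgroup $\Gamma_1$ of finite index maps onto $\mathbb Z$. Put $Q=\Gamma/\Gamma_1$. Induction gives a homomorphism $\rho:\Gamma\to\mathbb Z^Q\rtimes Q$ and an element $\gamma\in\Gamma_1$ with $0\ne\rho(\gamma)\in\mathbb Z^Q$.

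Choose a closed hyperbolic surface $S_0$ and a surjection $\pi_1(S_0)\to Q$ that factors through the fundamental group of a handlebody. It kills some simple closed geodesic. In the corresponding cover $S$, this geodesic has $|Q|$ disjoint, pairwise non-isotopic lifts, which $Q$ permutes simply transitively. Their Dehn twists and the deck group define a homomorphism $\iota:\mathbb Z^Q\rtimes Q\to\mathrm{Mod}(S)$.

Let $\mu_n$ be the endomorphism $(v,q)\mapsto(nv,q)$. Then $\iota\mu_n\rho(\gamma)$ is the $n$-th power of a fixed non-trivial multitwist. These powers are pairwise non-conjugate for $n\ge1$. Hence so are the homomorphisms $\iota\mu_n\rho$, and (1) fails. ∎

**Proof of Theorem C.** Let $\Gamma$ be finitely presented, and take the $\varphi_n$ above to be non-elementary. Suppose $\Gamma$ is not large. Then $\Gamma_0$ is finitely presented and not large, and the restrictions $\varphi_n|_{\Gamma_0}$ are non-elementary. Write $\Gamma_0^{(k)}$ for the terms of the derived series.

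Since $\mathbb Z/p*\mathbb Z/p$ is large, Proposition 5.4 applies to $\Gamma_0$. We claim that $\Gamma_0^{(2)}$ fixes a good arc.

This is clear in case (i). Case (iii) is excluded by Lemma 5.5. In case (ii), let $J$ be a good arc fixed by $C$. By Lemmas 5.5 and 5.1(1), $\varphi(\Gamma_0^{(1)})$ lies in $\mathcal G_J$ if $J$ has type (a), and in $E$ if $J$ has type (b). In both cases $\Gamma_0^{(2)}$ fixes $J$, which proves the claim.

By Proposition 4.1(2), $\varphi(\Gamma_0^{(3)})$ lies in a fixator. Intersect all its conjugates under $\varphi(\Gamma_0)$. The result is a fixator $\prod_\omega\mathrm{Fix}(\Lambda_n)$ that contains $\varphi(\Gamma_0^{(3)})$ and is normalized by $\varphi(\Gamma_0)$.

Since $\Gamma_0$ is finitely generated, $\varphi_n(\Gamma_0)$ a.s. normalizes $\mathrm{Fix}(\Lambda_n)$. Therefore
$$\mathrm{Fix}(\Lambda_n)=\mathrm{Fix}\big(\varphi_n(\Gamma_0)\,\Lambda_n\big)=1,$$
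because the orbit of a curve under a pseudo-Anosov element fills $S$. Thus $\varphi(\Gamma_0)$ is solvable.

However, there are only finitely many pairs of words of length at most $w$ in a fixed finite generating set of $\Gamma_0$. By (G7), one such pair a.s. has $\varphi_n$-images that generate a free group of rank two. So $\varphi(\Gamma_0)$ contains a free group of rank two, which is a contradiction. ∎

## References

- **[BDS]** J. Behrstock, C. Druţu, M. Sapir, *Median structures on asymptotic cones and homomorphisms into mapping class groups*, Proc. London Math. Soc. 102 (2011); arXiv:0810.5376.
- **[BDS2]** J. Behrstock, C. Druţu, M. Sapir, *Homomorphisms into mapping class groups. An addendum*, arXiv:1005.5056.
- **[BBF1]** M. Bestvina, K. Bromberg, K. Fujiwara, *Constructing group actions on quasi-trees and applications to mapping class groups*, Publ. Math. IHÉS 122 (2015).
- **[BBF2]** M. Bestvina, K. Bromberg, K. Fujiwara, *Proper actions on finite products of quasi-trees*, Ann. H. Lebesgue 4 (2021); arXiv:1905.10813.
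- **[BBFS]** M. Bestvina, K. Bromberg, K. Fujiwara, A. Sisto, *Acylindrical actions on projection complexes*, Enseign. Math. 65 (2019).
- **[Bo1]** B. Bowditch, *Tight geodesics in the curve complex*, Invent. Math. 171 (2008).
- **[Bo2]** B. Bowditch, *Some properties of median metric spaces*, Groups Geom. Dyn. 10 (2016).
- **[Br]** M. Bridson, *On the subgroups of right-angled Artin groups and mapping class groups*, Math. Res. Lett. 20 (2013).
- **[GH]** D. Groves, M. Hull, *Homomorphisms to acylindrically hyperbolic groups I: Equationally noetherian groups and families*, Trans. Amer. Math. Soc. 372 (2019).
- **[Gu]** V. Guirardel, *Actions of finitely generated groups on ℝ-trees*, Ann. Inst. Fourier 58 (2008), 159–211.
- **[Iv1]** N. Ivanov, *Subgroups of Teichmüller modular groups*, Transl. Math. Monogr. 115, AMS, 1992.
- **[Iv2]** N. Ivanov, *Fifteen problems about the mapping class groups*, Proc. Sympos. Pure Math. 74, AMS, 2006.
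- **[LP]** G. Levitt, F. Paulin, *Geometric group actions on trees*, Amer. J. Math. 119 (1997).
- **[Lu]** A. Lubotzky, *Free quotients and the first Betti number of some hyperbolic manifolds*, Transform. Groups 1 (1996).
- **[Ma]** J. Mangahas, *Uniform uniform exponential growth of subgroups of the mapping class group*, Geom. Funct. Anal. 19 (2010).
- **[MM1]** H. Masur, Y. Minsky, *Geometry of the complex of curves I: Hyperbolicity*, Invent. Math. 138 (1999).
- **[MM2]** H. Masur, Y. Minsky, *Geometry of the complex of curves II: Hierarchical structure*, Geom. Funct. Anal. 10 (2000).
- **[Oh]** B. Ohana, *On equational noetherianity of colorable hierarchically hyperbolic groups*, arXiv:2410.00977.
- **[Pa]** L. Paris, *Residual $p$ properties of mapping class groups and surface groups*, Trans. Amer. Math. Soc. 361 (2009); arXiv:math/0703703.
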